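# Symmetric powers of supersingular K3 surfaces are unirational

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a supersingular K3 surface over an algebraically closed field of any characteristic $p>0$. We prove that $\operatorname{Sym}^nX$ and $\operatorname{Hilb}^nX$ are unirational for every $n\ge2$. The new case is the generic one, Artin invariant $10$, where $X$ itself is not known to be uniruled. Consequently, a K3 surface is supersingular if and only if its symmetric square is unirational.

## 1. Introduction

Let $k$ be an algebraically closed field of characteristic $p>0$. A K3 surface $X/k$ is *supersingular* if its formal Brauer group has infinite height. A variety is *unirational* if it admits a dominant rational map, possibly inseparable, from a projective space.

### Previous results

Artin [A] conjectured that a supersingular K3 surface has Picard rank $22$. Maulik [Ma] proved this when $X$ has a polarization of degree $2d$ with $p>2d+4$. The restriction was removed by Charles [Ch] for $p\ge5$, by Madapusi Pera [MP] for $p\geq3$, and by Kim–Madapusi Pera [KM] for $p=2$. Thus $\operatorname{NS}(X)$ has discriminant $-p^{2\sigma}$, where $1\le\sigma\le10$ is the *Artin invariant*. The general member of the nine-dimensional supersingular family has $\sigma=10$.

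The conclusion has since been strengthened in two ways.

* The Chow motive of $X$ is of Tate type (Fakhruddin [Fa]; see [FL] for all $p$). Fu–Huang–Li [FHL] extend this to many symplectic varieties.
* Artin, Rudakov, Shafarevich and Shioda conjectured that $X$ is unirational. This holds for $p=2$ [RS1]. The general proof proposed in [Li] has a gap [BL2]. Zou [Z] recently proved the conjecture for $\sigma\le9$ and for certain special surfaces with $\sigma=10$. The general case $\sigma=10$, $p$ odd, remains open.

Fu and Li [FL] conjectured more generally that supersingular irreducible symplectic varieties are unirational. For $\operatorname{Hilb}^nX$ this was known, to my knowledge, only when $X$ itself is known to be unirational.

### The new result

**Theorem.** *Let $X$ be any supersingular K3 surface over $k$. Then $\operatorname{Sym}^nX$, and hence $\operatorname{Hilb}^nX$, is unirational for every $n\ge2$.*

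**Corollary.** *For a K3 surface $X/k$, the following are equivalent:*

1. *$X$ is supersingular;*
2. *$\operatorname{Sym}^nX$ is unirational for all $n\ge2$;*
3. *$\operatorname{Sym}^nX$ is unirational for some $n\ge1$.*

There is no hypothesis on $p$, on a polarization, or on $\sigma$. The conclusion implies Picard rank $22$, which is Maulik's conclusion; our proof uses that known result as an input. The theorem settles the Fu–Li conjecture for all Hilbert schemes of at least two points on K3 surfaces. It therefore also settles it for the moduli spaces of sheaves of dimension at least four that are shown in [FL, §4] to be birational to Hilbert schemes. We do not prove the case $n=1$.

### Method

We consider a variety $P$ parametrizing a Brauer class on $X$, a curve in a genus $n$ linear system, and a twisted line bundle on that curve. Taking $p$-th powers of line bundles shows that $P$ dominates $\operatorname{Sym}^nX$. Up to inseparability, $P$ carries a rational action of $\mathbb G_a$. A Fourier–Mukai transform supplies a birational automorphism $\gamma$ of $P$. An intersection inequality shows that the conjugates of the action by powers of $\gamma$ have no common nonconstant invariant. This forces $P$ to be unirational.

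Moving Brauer classes and multiplying by $p$ are ideas from [A, Li, Lb, BL1, Z]. The transform is that of [Br, DP]. Lemma 2.1 is a variant of a familiar argument about groups generated by additive group actions; compare [AFKKZ].

## 2. A criterion for unirationality

A superscript "perf" denotes perfect closure.

**Lemma 2.1.** *Let $V/k$ be a variety and put $\mathbf F=k(V)^{\rm perf}$. Let $\mathbf F_i\subset\mathbf F$, $i\in I$, be perfect subfields containing $k$, such that $\mathbf F=\mathbf F_i(u_i)^{\rm perf}$ with $u_i$ transcendental over $\mathbf F_i$. If $\bigcap_i\mathbf F_i=k$, then $V$ is unirational.*

*Proof.* We may assume $V$ affine. Fix an algebraically closed field $\mathbb U$ of infinite transcendence degree over $k$. Regard generic points of $V$ as $k$-embeddings $x:\mathbf F\to\mathbb U$. For $c$ transcendental over $x(\mathbf F)$, let $x*_ic$ be the generic point that agrees with $x$ on $\mathbf F_i$ and sends $u_i$ to $c$.

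Given a word $w=i_1\cdots i_m$, choose $c_1,\dots,c_m$ algebraically independent over $x(\mathbf F)$. Let $Z_w(x)\subset V_{\mathbb U}$ be the locus over $x(\mathbf F)$ of the point
$$x*_{i_1}c_1*_{i_2}\cdots *_{i_m}c_m .$$
For some $r$, this point has coordinates in $x(\mathbf F)(c_1^{1/p^r},\dots,c_m^{1/p^r})$. Hence $Z_w(x)$ is irreducible, unirational, and defined over $x(\mathbf F)$. It does not depend on the $c_j$, and its dimension does not depend on $x$. Choose $w$ for which this dimension is maximal.

Fix $i$ and put $y=x*_ic$. Then $x=y*_ix(u_i)$, so $Z_w(x)\subset Z_{iw}(y)$. By maximality these varieties are equal. The smallest field of definition of $Z_w(x)$ is therefore contained in
$$x(\mathbf F)\cap y(\mathbf F)=x(\mathbf F_i).$$
This holds for every $i$, so $Z_w(x)$ is defined over $k$. It contains a point generic over $k$, so it equals $V_{\mathbb U}$. Thus $V_{\mathbb U}$ is unirational. Spreading out a parametrization and specializing to a general $k$-point proves the lemma. ∎

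## 3. An elliptic fibration and a linear system

In §§3–6 we assume that **$p$ is odd, $X$ is supersingular with $\sigma=10$, and $n\in\{2,3\}$.**

**Lemma 3.1.** *There is an even positive definite lattice $L$ of rank $20$, with discriminant group $(\mathbb Z/p)^{18}$, that has no vector of square $2$.*

*Proof.* Call vectors of square $2$ roots.

Suppose $p=3$. Put $M=A_2^{\oplus10}$, so that $M/3M^\vee=\mathbb F_3^{10}$, with a multiple of the standard bilinear form. Let $D\subset\mathbb F_3^{10}$ be the direct sum of the self-dual tetracode of length four and two copies of $\langle(1,1,1)\rangle$. It is self-orthogonal of dimension four, and no coordinate vanishes on it. Let $L\subset M$ be the preimage of $D^\perp$.

Then $\det L=3^{10}\cdot3^8$. The lattice $3L^\vee$ is the preimage of $D$, so it lies in $L$. Roots of $M$ reduce to words of weight one, and $D^\perp$ has no such word.

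Suppose $p\ge5$. Let $O$ be a maximal order in the definite quaternion algebra of discriminant $p$, with the form $\operatorname{trd}(a\bar b)$. It is even, has discriminant group $(\mathbb Z/p)^2$, and has at most three pairs of roots, namely its units. Three hyperplanes through the origin do not cover $\mathbb F_3^4$. So some $y\in O$ pairs nontrivially modulo $3$ with every root.

Put $L_0=E_8(p)\oplus E_8(p)\oplus O$. Choose $z_1,z_2\in E_8$ with $z_1^2=4$ and $z_2^2\in\{0,2,4\}$ so that $x=(z_1,z_2,y)\in L_0$ has square divisible by $3$. Changing $x$ by an element of $3L_0$, arrange that $18\mid x^2$. The Kneser neighbour
$$L=\{w\in L_0:w\cdot x\equiv0\bmod3\}+\mathbb Z\,x/3$$
is even and has the same discriminant group as $L_0$. It contains no root of $L_0$, by the choice of $y$.

A vector of $L\setminus L_0$ has first component in $\pm z_1/3+E_8$. The vector $z_1$ is shortest in $z_1+3E_8$, since $3\sqrt2-2>2$. So a vector of $L\setminus L_0$ has square at least $4p/9>2$. ∎

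By [RS2], $\operatorname{NS}(X)$ is the unique even lattice of signature $(1,21)$ with discriminant group $(\mathbb Z/p)^{20}$. Hence
$$\operatorname{NS}(X)=\langle E,E'\rangle\oplus L(-1),\qquad E^2=E'^2=0,\quad E\cdot E'=p.$$
After reflections and a change of sign, $E$ is nef. It is then the fibre class of a genus one fibration $X\to\mathbb P^1$. We have
$$E\cdot\operatorname{NS}(X)=p\mathbb Z,\qquad l^2\le0\ \text{ and }\ l^2\ne-2\quad\text{for all }l\in E^\perp\subset\operatorname{NS}(X).\tag{1}$$
All fibres are integral, by (1) and the primitivity of $E$. The generic fibre is smooth: its group of degree zero line bundles is $E^\perp/\mathbb ZE\cong\mathbb Z^{20}$, whereas this group is torsion for a quasi-elliptic fibration.

The form on $L/pL$ has rank two, so it represents every element of $\mathbb F_p$. We can therefore choose $y\in L(-1)$ and $j\in\mathbb Z$ such that $H=E'+y+jE$ satisfies
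$$H^2=2n-2,\qquad H\cdot E=p.$$

**Lemma 3.2.** *The system $|H|\cong\mathbb P^n$ is base point free, and its general member is smooth of genus $n$. All members are reduced and connected. The open set $B\subset|H|$ of integral members has complement of codimension at least two.*

*Proof.* Riemann–Roch gives $\dim|H|\ge n$. By (1), each member consists of one integral horizontal curve $C'$ and some number $j\geq 0$ of fibres. From
$$-2\le C'^2=2n-2-2jp$$
we get $jp\le n$. Thus $j=0$, unless $n=p=3$ and $j=1$. In that case $C'$ is the unique $(-2)$-curve of class $H-E$, and these members form a line. In particular all members are reduced and connected, and integral members exist.

By Saint-Donat [SD], $|H|$ is then base point free of dimension $n$. Its morphism is either birational onto a surface with rational double points or of degree two. Since $p$ is odd, the general member is smooth in either case. ∎

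Let $\mathcal C\to B$ be the universal integral curve. A general line bundle of degree $n$ on a genus $n$ curve has a unique effective divisor, and $n$ general points of $X$ lie on a unique member of $|H|$. Hence
$$\operatorname{Pic}^n_{\mathcal C/B}\ \text{ is birational to }\ \operatorname{Sym}^nX.\tag{2}$$

## 4. Twisted line bundles and an additive group action

### The family of gerbes

We use the following theorem of Artin and Bragg–Lieblich [BL1, §§2.1–2.2, in particular Theorem 2.2.6].

**Fact 4.1.** *Let $S$ be a supersingular K3 surface over an algebraically closed field of odd characteristic, with structure map $q$. The fppf sheaf $R^2q_*\mu_p$ is a smooth group scheme with identity component $\mathbb G_a$. The points of this component surject onto $\operatorname{Br}(S)$. The kernel is the finite nonzero group $p\operatorname{NS}(S)^\vee/p\operatorname{NS}(S)$.*

Let $T=\operatorname{Spec}k[t]$ be this identity component for $X$. Since $R^1q_*\mu_p=0$, a point of $X$ gives a splitting
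$$H^2(X\times Z,\mu_p)=H^2(Z,\mu_p)\oplus (R^2q_*\mu_p)(Z),$$
functorial in the $k$-scheme $Z$. We obtain a $\mu_p$-gerbe $\alpha$ on $X\times T$, with $\alpha_0$ trivial and $\alpha_{t+t'}\cong\alpha_t+\alpha_{t'}$ on $X\times T^2$. Such isomorphisms are unique up to $2$-isomorphism, because $H^1(X\times T^m,\mu_p)=0$ for all $m$.

Put
$$\kappa=k(t)^{\rm perf},\qquad\Omega=\bar\kappa.$$
Then $\operatorname{Br}(\kappa)=0$ by Tsen's theorem. By Fact 4.1, the Brauer class of $\alpha$ on $X_\Omega$ has order $p$.

An $\alpha$-twisted sheaf or bounded complex $W$ has a Mukai vector
$$v(W)=\operatorname{ch}(W)\sqrt{\operatorname{td}X}\ \in\ \Lambda:=\mathbb Q\oplus\operatorname{NS}(X)_{\mathbb Q}\oplus\mathbb Q;$$
see [BL1, §4.1]. It is constant in flat families and is the usual Mukai vector at $t=0$. Riemann–Roch reads $\chi(W,W')=-\langle v(W),v(W')\rangle$, where
$$\langle(r,l,s),(r',l',s')\rangle=l\cdot l'-rs'-r's .$$

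**Lemma 4.2.** *The Mukai vectors of objects of $D^b(X_\Omega,\alpha)$ span $\Lambda$ and lie in $p\mathbb Z\oplus\operatorname{NS}(X)\oplus\mathbb Z$.*

*Proof.* Points, twisted line bundles on curves, and any one twisted sheaf of positive rank give a spanning set. Ranks are divisible by the order $p$ of the Brauer class.

A twisted sheaf is defined over a finite extension of $k(t)$. It extends to a flat twisted sheaf over a discrete valuation ring of that extension lying above $t=0$. Its special fibre is an ordinary sheaf on $X$, whose Mukai vector is integral. ∎

### The variety $P$

If $\mathcal L$ is an $\alpha_t$-twisted line bundle on a curve, then $\mathcal L^{\otimes p}$ is an ordinary line bundle. Put $\deg\mathcal L=\frac1p\deg\mathcal L^{\otimes p}$.

Twisted line bundles exist on every geometric fibre of $\mathcal C\times T\to B\times T$, and they are unobstructed. So they exist étale locally on $B\times T$. Their degree modulo $\mathbb Z$ is locally constant and vanishes at $t=0$, so all degrees are integers.

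Let $P^d\to B\times T$ be the relative Picard space of twisted line bundles of degree $d$. It is an étale torsor under $\operatorname{Pic}^0_{\mathcal C/B}\times T$. It is separated and quasi-finite over $\operatorname{Pic}^{pd}_{\mathcal C/B}\times T$, so it is a smooth variety. Set
$$P=P^{n-1}.$$
Its points are twisted sheaves with Mukai vector
$$v=(0,H,0).$$
We write $P_0$, $P_\kappa$ and $P_\Omega$ for its fibres over the corresponding points of $T$. Thus $P_0=\operatorname{Pic}^{n-1}_{\mathcal C/B}$.

**Lemma 4.3.** *The variety $P$ dominates $\operatorname{Sym}^nX$.*

*Proof.* The integers $H\cdot E=p$ and $H^2=2n-2$ are coprime. Choose a divisor $D$ on $X$ with $D\cdot H=n-p(n-1)$. The map $\mathcal L\mapsto\mathcal L^{\otimes p}(D)$ from $P$ to $\operatorname{Pic}^n_{\mathcal C/B}$ is dominant. Apply (2). ∎

### The action

Let $K=k(B)^{\rm perf}$, and let $A/K$ be the Jacobian of the generic curve. Put
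$$G=P^0\times_B\operatorname{Spec}K,\qquad Q=P\times_B\operatorname{Spec}K,\qquad Q_0=P_0\times_B\operatorname{Spec}K.$$
Tensor product and the additivity of $\alpha$ make $G$ a smooth connected commutative group, with an exact sequence
$$0\to A\to G\xrightarrow{\,t\,}\mathbb G_a\to0 .$$
The variety $Q$ is a $G$-torsor, and $Q_0\subset Q$ is an $A$-torsor.

The homomorphism $G\to A$, $\mathcal N\mapsto\mathcal N^{\otimes p}$, restricts to an isogeny of $A$. Let $U$ be the reduced identity component of its kernel. Since $K$ is perfect, $U$ is a smooth connected group of dimension one. The map $U\to\mathbb G_a$ is an isogeny, so $U\cong\mathbb G_a$ over $K$. Moreover $U\times A\to G$ is an isogeny, and therefore
$$Q_0\to Q/U\ \text{ is finite and surjective.}\tag{3}$$

The $\mathbb G_a$-torsor $Q\to Q/U$ is generically trivial. So if we put
$$\mathbf F=k(P)^{\rm perf}=K(Q)^{\rm perf},\qquad \mathbf F_0=K(Q/U)^{\rm perf},$$
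then
$$\mathbf F=\mathbf F_0(u)^{\rm perf}\quad\text{with $u$ transcendental over }\mathbf F_0.\tag{4}$$

## 5. An inequality for invariant functions

Let $W\in D^b(X_\Omega,\alpha)$ satisfy $v(W)\perp v$. The lines
$$\det R\!\operatorname{Hom}(W,\mathcal L),\qquad\mathcal L\in P_\Omega,$$
form a line bundle $\lambda(W)$ on $P_\Omega$. No universal sheaf is needed: scalar automorphisms of $\mathcal L$ act trivially, since $\chi(W,\mathcal L)=0$. If $W$ has rank $r$, then $\lambda(W)$ is numerically $-r\Theta$ on the Picard variety of each smooth curve, where $\Theta$ is the theta divisor.

**Lemma 5.1.** *Every line bundle on $P_\Omega$ has a positive power of the form $\lambda(W)$.*

*Proof.* In this proof, $C$ is the generic curve over $\Omega(B)$ and $J$ is its Jacobian.

The universal curve over $|H|$ is a projective bundle over $X$. Hence $\operatorname{Pic}(X)\to\operatorname{Pic}(C)$ is surjective. So $J(\Omega(B))\otimes\mathbb Q$ is spanned by restrictions of classes $l\in\operatorname{NS}(X)$ with $l\cdot H=0$.

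Next consider the fibre square of the universal curve over $|H|$. It is a $\mathbb P^{n-2}$-bundle over the open subset of $X\times X$ consisting of pairs separated by $|H|$. Also $\operatorname{Pic}(X\times X)=\operatorname{Pic}(X)^{\oplus2}$, and $|H|$ cuts out the canonical system on $C$. It follows that $\operatorname{Pic}(C\times C)$ is generated by pullbacks from the factors, the diagonal, and the graph of the hyperelliptic involution if there is one. Thus $\operatorname{End}_{\Omega(B)}(J)\otimes\mathbb Q=\mathbb Q$.

Now take a line bundle on $P_\Omega$. We may replace it by positive powers. By the last paragraph, it is numerically a multiple of $\Theta$ on the generic fibre over $B$. Subtracting some $\lambda(W)$ makes it numerically trivial there. It then defines a rational point of $J^\vee=J$.

If $W$ is a difference of twisted line bundles on curves, with $c_1(W)=l$ and $l\cdot H=0$, then $\lambda(W)$ defines the point $\pm l|_C$. After subtracting such a class, our bundle is trivial on the generic fibre. The fibres of $P_\Omega\to B_\Omega$ are integral, so the bundle is then a pullback of some $\mathcal O(d)$. Finally, the pullback of $\mathcal O(1)$ is $\lambda(\mathcal O_x)$ for a point $x\in X$. ∎

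**Proposition 5.2.** *Let $\varphi\in\mathbf F_0\cap\kappa(P_\kappa)$, and let $D$ be its polar divisor on $P_\Omega$. Suppose that $\mathcal O(jD)\cong\lambda(W)$ with $j>0$, and write $v(W)=(r,l,s)$. Then*
$$-s\le r\le0 .$$
*If $s=0$, then $\varphi\in k$.*

*Proof.* Replacing $\varphi$ by a $p$-power, and $W$ by the corresponding multiple, we may assume that $\varphi$ lies in $k(P)$ and in $K(Q/U)$. Write $\varphi=a_0/a_1$, where $a_0,a_1$ are sections of a line bundle $\mathcal A$ on $P$ with no common divisorial zero.

*Step 1: specialization to $t=0$.* Choose a finite extension of $k(t)$ over which $W$ and the given isomorphism are defined. Let $R$ be a discrete valuation ring of it above $t=0$. Extend $W$ to a perfect twisted complex on $X_R$. Its derived special fibre $W_0$ is an ordinary complex on $X$ with Mukai vector $(r,l,s)$.

The scheme $P_R$ is smooth over $R$, and its special fibre is integral and principal. So line bundles on $P_R$ are determined by their generic fibres. Hence
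$$\mathcal A^{\otimes j}|_{P_0}\cong\lambda(W_0).\tag{5}$$

*Step 2: the theta divisor is not in the base locus.* On $Q$, the common zero locus of $a_0,a_1$ is the preimage of the indeterminacy locus of $\varphi$ on the smooth variety $Q/U$. That locus has codimension at least two. By (3), the common zero locus meets $Q_0$ in codimension at least two.

Let $\Theta\subset P_0$ be the closure of the theta divisor of the generic curve. We have shown that one of $a_0,a_1$ does not vanish identically on $\Theta$. In particular $\mathcal A|_{Q_0}$ has a nonzero section, and (5) gives $r\le0$.

*Step 3: complete curves covering $\Theta$.* A general point of $\Theta$ is $\mathcal O_C(x_1+\dots+x_{n-1})$, with $C$ and the $x_i$ general. The $x_i$ lie in a general canonical divisor of $C$, which is reduced because $p$ is odd. This divisor is the base locus of a general pencil $\ell\subset|H|$. By Lemma 3.2, $\ell\subset B$.

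The total space of the pencil is the blowup $b:\widetilde X\to X$ of its $2n-2$ distinct base points. Let $e_i$ be the exceptional curve over $x_i$. The line bundle $\mathcal O_{\widetilde X}(e_1+\dots+e_{n-1})$ defines a morphism $\ell\to\Theta$ through the chosen general point. By Step 2, $\deg_\ell\mathcal A\ge0$.

The determinant of a perfect complex of rank zero on $\mathbb P^1$ has degree equal to the Euler characteristic of the complex. Also $Rb_*\mathcal O(\sum e_i)=\mathcal O_X$. Thus (5) gives
$$0\le j\deg_\ell\mathcal A=\chi\Bigl(\widetilde X,\ Lb^*W_0^\vee\otimes\mathcal O\bigl(\textstyle\sum e_i\bigr)\Bigr)=\chi(W_0,\mathcal O_X)=r+s.\tag{6}$$

*Step 4: the case $s=0$.* The inequalities give $r=0$. So $\mathcal A|_{Q_0}$ is numerically trivial, and $\varphi$ is constant on $Q_0$. By (3), $\varphi\in K\cap k(P)=k(B)$. Hence $\mathcal A$ is the pullback of $\mathcal O(d)$, where $d$ is the degree of the polar divisor of $\varphi$ on $|H|$. By (6), $d=0$, so $\varphi\in k$. ∎

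## 6. A birational automorphism

Put
$$e=(0,E,0),\qquad f=(1,0,0)\in\Lambda .$$
Then $\langle v,e\rangle=p$, and $f$ is isotropic and orthogonal to $v$ and $e$.

**Proposition 6.1.** *There are a Fourier–Mukai autoequivalence $\Psi$ of $D^b(X_\kappa,\alpha)$ and a birational automorphism $\gamma$ of $P_\kappa$ with the following properties.*

1. *The isometry $\psi$ of $\Lambda$ induced by $\Psi$ fixes $v$. There is $a\in f^\perp$ with $\langle a,a\rangle<0$ such that, for all $m\in\mathbb Z$,*
$$\psi^m(x)=x+m\langle x,f\rangle a-m\langle x,a\rangle f-\tfrac{m^2}{2}\langle a,a\rangle\langle x,f\rangle f.\tag{7}$$
2. *The map $\gamma$ is an isomorphism between open subsets whose complements have codimension at least two. On these subsets it is given by $\mathcal L\mapsto\Psi(\mathcal L)$.*

*Proof.* **Step 1: a dual K3 surface.** Let $Y/\kappa$ be the moduli space of $\alpha$-twisted sheaves with Mukai vector $e$ that are torsion-free of rank one on a fibre of $X\to\mathbb P^1$. Since the fibres are integral, these sheaves are stable for every polarization. The space $Y$ is a K3 surface, and the universal twisted sheaf $\mathcal E$ gives an equivalence [BL1, §4.1]
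$$\Phi:D^b(X_\kappa,\alpha)\to D^b(Y,\beta)$$
for some $\beta\in\operatorname{Br}(Y)$. We normalize it so that the derived fibre of $\Phi(W)$ at $y$ is $R\!\operatorname{Hom}(\mathcal E_y,W)[1]$.

Étale locally on $\mathbb P^1_\kappa$, the Brauer class of $\alpha$ vanishes and the fibration has a section. There $Y$ is the compactified Jacobian of a Weierstrass fibration and $\mathcal E$ is its Poincaré sheaf. Thus $Y\to\mathbb P^1$ is elliptic, and $\Phi(\mathcal O_x)=\mathcal G_x$ is a torsion-free twisted sheaf of rank one on a fibre. Denote the fibre class by $F_1$.

If $v(W)=(r,l,s)$, then $\Phi(W)$ has rank $\langle e,v(W)\rangle=E\cdot l$. By (1) and Lemma 4.2,
$$\text{every $\beta$-twisted sheaf on $Y_\Omega$ has rank divisible by }p.\tag{8}$$
Taking first Chern classes of objects of rank zero gives an isometry
$$e^\perp/\mathbb Qe\ \cong\ \operatorname{NS}(Y_\Omega)_{\mathbb Q},\qquad(0,0,1)\mapsto F_1.\tag{9}$$
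So $Y_\Omega$ has Picard rank $22$, and $\operatorname{Gal}(\Omega/\kappa)$ acts trivially on its Picard group. Since $\operatorname{Br}(\kappa)=0$, the Hochschild–Serre sequence gives
$$\operatorname{Pic}(Y)=\operatorname{Pic}(Y_\Omega),\qquad\operatorname{Br}(Y)\hookrightarrow\operatorname{Br}(Y_\Omega).\tag{10}$$

**Step 2: a second fibration on $Y$.** Let $F_2$ be the image of $-f$ under (9). Then $F_2^2=0$ and $F_1\cdot F_2=1$. We claim that $F_2$ is positive on every $(-2)$-curve $R\subset Y_\Omega$.

Apply $\Phi^{-1}$ to a twisted line bundle on $R$, and let $(r,l,s)$ be the resulting Mukai vector. Then
$$l\cdot E=0,\qquad l^2-2rs=-2,\qquad -r=R\cdot F_1\ge0,\qquad s=R\cdot F_2 .$$
By Lemma 4.2 and (1), $rs=1+l^2/2$ is nonzero, at most $1$, and divisible by $p$. Hence $rs<0$, so $s>0$, as claimed.

It follows that a positive multiple of $F_2$ defines a genus one fibration with irreducible fibres. By (10), it is defined over $\kappa$. The degree zero line bundles on its generic fibre form a group of rank $20$, so that fibre is smooth. Let $g\in\operatorname{Aut}(Y)$ be translation by one of infinite order.

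The isometry $g^*$ of $\operatorname{NS}(Y)_{\mathbb Q}$ fixes $F_2$ and acts trivially on $F_2^\perp/\mathbb QF_2$. It is not the identity, because translation by a non-torsion point moves every divisor class of nonzero degree. So $g^*$ is a nontrivial Eichler transvection along $F_2$, that is, an isometry of the shape (7).

**Step 3: the autoequivalence.** The automorphism $g$ acts on the group $\mathbb G_a$ of Fact 4.1 for $Y_\Omega$ by a scalar. This scalar preserves a finite nonzero subgroup, so it is a root of unity. Replace $g$ by a power. By (10), we then have $g^*\beta=\beta$, and $g^*$ lifts to an autoequivalence of the category of $\beta$-twisted sheaves on $Y$.

Consider the Mukai vectors $v'$ of objects such that $\langle v',e\rangle=p$ and $\langle v',v'\rangle=\langle v,v\rangle$. Each is determined by the image of $v'-v$ under (9). By Lemma 4.2, these images lie in a lattice. Tensoring on $Y$ with $N\in\operatorname{Pic}(Y)$ changes the image by $pN$. So there are finitely many $\operatorname{Pic}(Y)$-orbits of such vectors, and $g^*$ permutes them. After replacing $g$ by a further power, we can choose $N$ such that
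$$\Psi=\Phi^{-1}\circ\bigl(N\otimes g^*(-)\bigr)\circ\Phi$$
fixes $v$.

The isometry $\psi$ also fixes $e$, which corresponds up to sign to the class of a point of $Y$. The plane spanned by $v$ and $e$ is nondegenerate. Its orthogonal complement contains $f$ and maps isomorphically to $e^\perp/\mathbb Qe$. On this complement, $\psi$ is the nontrivial transvection $g^*$. This gives (7), and $\langle a,a\rangle<0$ by the Hodge index theorem on $Y$. Part 1 is proved.

**Step 4: $\Psi^{\pm1}(\mathcal L)$ is a sheaf.** Work over $\Omega$, and let $\mathcal L\in P_\Omega$. Its support is an integral horizontal curve. Thus $\operatorname{Hom}(\mathcal E_y,\mathcal L)=0$ for every $y$, and Serre duality gives $\operatorname{Ext}^2(\mathcal E_y,\mathcal L)=0$. Hence $\Phi(\mathcal L)$ is locally free of rank $p$.

Put $\mathcal M=\Psi^{\pm1}(\mathcal L)$. By the definition of $\Psi$, the object $\mathcal V=\Phi(\mathcal M)$ is also locally free of rank $p$. Therefore
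$$\operatorname{Ext}^i(\mathcal M,\mathcal O_x)=H^i(Y_\Omega,\mathcal V^\vee\otimes\mathcal G_x)\tag{11}$$
vanishes for $i\ne0,1$. Since $v(\mathcal M)=v$, the Euler characteristic of (11) is zero. So $\mathcal M$ is locally a complex of two free modules of equal rank, in degrees $-1$ and $0$.

By (8), the restriction of $\mathcal V$ to the generic fibre of $|F_1|$ has no twisted subsheaf of rank strictly between $0$ and $p$. It is therefore semistable. It remains so on the geometric generic fibre, since Harder–Narasimhan filtrations commute with field extension.

A semistable bundle of degree zero on a smooth genus one curve has no cohomology after a general degree zero twist. Hence (11) vanishes for all $i$ at the generic point $x$. The differential of the two-term complex is thus injective. So $\mathcal M$ is a pure one-dimensional sheaf with support in $|H|$. It is simple because $\mathcal L$ is. By Lemma 3.2, it is torsion-free of rank one on a reduced connected curve.

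**Step 5: the dimension count.** On a reduced connected projective curve of arithmetic genus $n$ with planar singularities, line bundles are dense in the moduli space of simple torsion-free sheaves of rank one [MRV, Theorem 2.3]. That space therefore has dimension $n$, and its non-invertible locus has dimension at most $n-1$. The same holds for twisted sheaves, because the Brauer class vanishes on each curve over $\Omega$.

The non-invertible sheaves on integral members of $|H|$ thus form a family of dimension at most $(n-1)+(n-1)$. The simple sheaves on non-integral members form a family of dimension at most $(n-2)+n$.

The functors $\Psi^{\pm1}$ act on families and are injective on isomorphism classes. Since $\dim P_\Omega=2n$, the closed sets
$$\{\mathcal L\in P_\Omega:\Psi^{\pm1}(\mathcal L)\notin P_\Omega\}$$
have codimension at least two. On their complements, $\Psi$ and $\Psi^{-1}$ induce mutually inverse morphisms. These are defined over $\kappa$ because $\Psi$ is. Part 2 follows. ∎

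## 7. Proofs of the main results

**Proposition 7.1.** *Under the assumptions of §§3–6, the $k$-variety $P$ is unirational.*

*Proof.* Pullback by $\gamma$ is an automorphism of $\kappa(P_\kappa)$. It extends to the perfect closure $\mathbf F$ of that field. Put $\mathbf F_m=(\gamma^m)^*\mathbf F_0$ for $m\in\mathbb Z$. By (4) and Lemma 2.1, it suffices to prove that $\bigcap_m\mathbf F_m=k$.

Let $\varphi$ lie in this intersection. Replacing it by a $p$-power, assume $\varphi\in\kappa(P_\kappa)$. Let $D$ be its polar divisor on $P_\Omega$. By Lemma 5.1, $\mathcal O(jD)\cong\lambda(W)$ for some $j>0$ and some $W$. Write $v(W)=(r,l,s)$.

By Proposition 6.1(2), the function $(\gamma^{-m})^*\varphi$ has polar divisor $(\gamma^{-m})^*D$. The identity $R\!\operatorname{Hom}(W,\Psi^{-m}\mathcal L)=R\!\operatorname{Hom}(\Psi^mW,\mathcal L)$ gives
$$\mathcal O\bigl(j(\gamma^{-m})^*D\bigr)\cong\lambda(\Psi^mW).$$
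This holds first outside codimension two, and then everywhere because $P_\Omega$ is smooth.

Write $v(\Psi^mW)=(r_m,l_m,s_m)$. Since $\langle v(W),f\rangle=-s$ and $\psi$ fixes $f$, formula (7) gives
$$s_m=s,\qquad r_m=\tfrac12\langle a,a\rangle\,s\,m^2+O(|m|).$$
Every function $(\gamma^{-m})^*\varphi$ lies in $\mathbf F_0$. Proposition 5.2 therefore gives $-s\le r_m\le0$ for all $m$. Since $\langle a,a\rangle\ne0$, this forces $s=0$. The last assertion of Proposition 5.2 now gives $\varphi\in k$. ∎

**Proof of the Theorem.** If $p=2$ or $\sigma\le9$, then $X$ is unirational by [RS1] and [Z, Theorem A], and so are its symmetric powers.

Otherwise, Proposition 7.1 and Lemma 4.3 show that $\operatorname{Sym}^2X$ and $\operatorname{Sym}^3X$ are unirational. Every $n\ge2$ has the form $2a+3b$ with $a,b\ge0$. Addition of zero-cycles gives a surjection
$$(\operatorname{Sym}^2X)^a\times(\operatorname{Sym}^3X)^b\to\operatorname{Sym}^nX .$$
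Finally, $\operatorname{Hilb}^nX$ is birational to $\operatorname{Sym}^nX$. ∎

**Proof of the Corollary.** Only (3)⇒(1) remains. If $\operatorname{Sym}^nX$ is unirational, then over any algebraically closed extension of $k$, any two of its points are joined by a chain of rational curves. In particular, $n[x]$ and $n[y]$ are rationally equivalent on $X$ for all points $x,y$. Thus $\operatorname{CH}_0(X)_{\mathbb Q}=\mathbb Q$ over a universal domain.

By the decomposition of the diagonal [BS], divisor classes span $H^2_{\text{ét}}(X,\mathbb Q_\ell(1))$. Hence $X$ has Picard rank $22$, and it is supersingular [A]. ∎
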